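\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\PN}{\mathsf P_N}
\newcommand{\msc}{\mu_{\mathrm{sc}}}

\title{Sharp upper-tail asymptotics and conditional fluctuations\\ for the largest eigenvalue of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

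\begin{abstract}
We consider real and complex Wigner matrices with sharp sub-Gaussian entries, such as random signs. For every level above the spectral edge, we find the probability that the largest eigenvalue exceeds it, up to a factor $1+o(1)$. This refines the large deviation principle of Guionnet and Husson. The ratio to the Gaussian probability converges to an explicit constant, which depends on the entries only through the fourth cumulant and the diagonal variance. Conditionally on the deviation, we also obtain the joint limit law of the overshoot, the largest eigenvalues of nearby minors, and the squared moduli of coordinates of the top eigenvector.
\end{abstract}

\section{Introduction and main results}

\subsection{Background}

Under typical scaling, the largest eigenvalue $\lambda_1$ of a Wigner matrix has Tracy-Widom fluctuations \cite{Sos,LY}. Tail estimates near the edge were obtained in \cite{FS,EX}. We are interested in the event that $\lambda_1$ exceeds the edge by an amount of order one.

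At the logarithmic scale, this event is well understood. The Gaussian case was treated in \cite{BDG}. Guionnet and Husson \cite{GH20} proved that the Gaussian rate function persists for sharp sub-Gaussian entries, and extended this to several eigenvalues in \cite{GH22}. Other sub-Gaussian laws were studied in \cite{AGH,CDG}. By \cite{CDG}, the sharp sub-Gaussian laws are exactly those whose rate function is Gaussian at every level. These results determine the probability up to a factor $e^{o(N)}$.

At a finer scale, one asks for the probability itself, as in the Bahadur-Rao theorem for sums \cite{BR}. This is known for Gaussian and other invariant ensembles \cite{For,BN,EKS}, whose eigenvalue density is explicit. It is also known for exponential last passage percolation, where the passage time is distributed as the largest eigenvalue of a complex Wishart matrix \cite{Joh}. In that model, sharp asymptotics lead to limit theorems under upper-tail conditioning \cite{BCT,BT,DS}. We know of no corresponding result for non-Gaussian Wigner matrices, even for the power of $N$ in front of the exponential.

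In this paper, we determine the sharp asymptotics for the whole sharp sub-Gaussian class, and use them to find conditional fluctuations.

\subsection{Wigner matrices}

Let $\F=\R$ if $\beta=1$, and $\F=\C$ if $\beta=2$.

\begin{definition}[Sharp sub-Gaussian Wigner matrix]\label{def:W}
Let $\mu$ and $\mu_{\mathrm d}$ be probability measures on $\R$ whose Laplace transforms are at most $e^{t^2/2}$ for all $t\in\R$. Assume that $\mu$ has variance $1$. Take independent variables $\xi_{jj}\sim\mu_{\mathrm d}$ and $\xi_{jk},\xi'_{jk}\sim\mu$ for $j<k$. Let $X$ be the self-adjoint $N\times N$ matrix with
\[
X_{jj}=\sqrt{\frac2{\beta N}}\,\xi_{jj},\qquad
X_{jk}=\frac{\xi_{jk}}{\sqrt N}\ \ (\beta=1),\qquad
X_{jk}=\frac{\xi_{jk}+\ii\xi'_{jk}}{\sqrt{2N}}\ \ (\beta=2).
\]
Its eigenvalues are $\lambda_1\ge\dots\ge\lambda_N$. We write $\sigma^2$ for the variance of $\mu_{\mathrm d}$, and $\kappa:=\int\xi^4\dd\mu-3$.
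\end{definition}

Expanding the Laplace transforms at $0$ shows that both measures are centered, that $\mu$ has third moment zero, and that $\kappa\le0$ and $\sigma^2\le1$. Standard normal laws give the GOE and the GUE.

For $x>2$, set
\begin{equation}\label{eq:z}
z_\pm:=\frac{x\pm\sqrt{x^2-4}}2,\qquad
\rho:=\frac\beta2\sqrt{x^2-4},\qquad
\Delta=\Delta(x):=\frac{z_+^2-z_-^2}2-2\log z_+ .
\end{equation}
Then $z_+z_-=1$ and $\Delta'(x)=\sqrt{x^2-4}$. The result of \cite{GH20} is that $N^{-1}\log\prob(\lambda_1>x)\to-\beta\Delta/2$.

\subsection{Main results}

Define
\begin{equation}\label{eq:Psi}
\begin{split}
\Psi_1&:=\frac{\kappa}{16}\bigl(3z_+^4-2-z_-^4\bigr)+\frac{\sigma^2-1}4\bigl(3z_+^2-2-z_-^2\bigr),\\
\Psi_2&:=\frac\kappa4\bigl(z_+^4-1\bigr)+(\sigma^2-1)\bigl(z_+^2-1\bigr).
\end{split}
\end{equation}

\begin{thm}[Sharp upper tail]\label{thm:tail}
As $N\to\infty$, uniformly for $x$ in compact subsets of $(2,\infty)$,
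\[
\prob(\lambda_1>x)=\PN\,(1+o(1)),\qquad
\PN:=
\begin{dcases}
\frac{e^{\Psi_1}\,e^{-N\Delta/2}}{\sqrt{2\pi Nz_+}\,(x^2-4)^{3/4}}&\text{if }\beta=1,\\
\frac{e^{\Psi_2}\,e^{-N\Delta}}{2\pi N(x^2-4)^{3/2}}&\text{if }\beta=2.
\end{dcases}
\]
\end{thm}

Thus the power of $N$ is universal, but the constant is not. The ratio to the Gaussian probability tends to $e^{\Psi_\beta}\le1$, with equality exactly when $\kappa=0$ and $\sigma^2=1$. The entries may be discrete.

We next condition on the deviation. Let $\lambda^{(j)}$ be the largest eigenvalue of the upper left block of $X$ of size $N-j$. Let $v$ be a unit eigenvector of $X$ for $\lambda^{(0)}=\lambda_1$.

\begin{thm}[Conditional fluctuations]\label{thm:cond}
Fix $x>2$ and $k\ge1$. Conditionally on $\lambda_1>x$,
\[
\Bigl(N(\lambda_1-x),\ \bigl(N(\lambda^{(j-1)}-\lambda^{(j)})\bigr)_{j=1}^k,\ \bigl(N|v(N+1-j)|^2\bigr)_{j=1}^k\Bigr)
\xrightarrow{d}
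\Bigl(\mathcal E/\rho,\ \bigl(z_+|h_j|^2\bigr)_{j=1}^k,\ \bigl(|h_j|^2\bigr)_{j=1}^k\Bigr).
\]
Here $\mathcal E,h_1,\dots,h_k$ are independent, $\mathcal E$ is exponential with mean $1$, and the $h_j$ are standard Gaussians in $\F$ with $\E|h_j|^2=1$.
\end{thm}

We do not treat the regime in which $x\downarrow2$ as $N\to\infty$, nor laws that are not sharp sub-Gaussian.

\subsection{Random sign matrices}

Let $\sqrt NX$ be a uniformly chosen symmetric matrix with entries $\pm1$. Then $\beta=1$, $\kappa=-2$ and $\sigma^2=1/2$. Theorem~\ref{thm:tail} gives an asymptotic count of the sign matrices with an eigenvalue above $x\sqrt N$. For $x=5/2$ we have $z_+=2$ and $\Psi_1=-891/128$, so the GOE probability is too large by a factor of about $10^3$. Taking $\sigma^2=0$ instead covers the centered adjacency matrix of the random graph $G(N,1/2)$.

\subsection{Method of proof and outline of the paper}

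The plan of the proof resembles that of Baik and Tripathi \cite{BT}, whose results motivate Theorem~\ref{thm:cond}. They start from a series of contour integrals due to Liu \cite{Liu}. After residues are collected, a single pair of integration variables, placed at critical points, carries the whole cost of the deviation. Its interaction with the other variables reduces to a rational factor, which can act as a spike in the sense of \cite{BBP}. Each nonleading term loses a strictly positive phase gap, and conditional laws are read off from ratios of sharp asymptotics. For $\beta=2$, our $\PN$ is $e^{\Psi_2}$ times the expression of \cite[Lemma~6.1]{BT}, written for the phase \eqref{eq:Theta} below.

Wigner matrices have no such series, and we use no theorem from \cite{BT}. Our main observation is that the one-pair term still exists. We write a sum over eigenvalues as a sum of residues, and turn it into an exact double contour integral averaged over a unit vector $u$. The average over the entries then reduces to a determinant $\det(1-B/\zeta)$, in which $B$ has bounded Hilbert-Schmidt norm. This determinant supplies the rational factor and part of the constant $\Psi_\beta$. A second outlier, or a localized $u$, costs a phase gap.

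Several ingredients are borrowed. Tilting by spherical integrals is the method of \cite{GH20}. Their contour representation is classical, and was used for instance in \cite{BL}. Expressing the density of states through a ratio of determinants is standard in the supersymmetry method \cite{Efe}. The expansion over matchings goes back to \cite{GG}, and fourth-cumulant factors for characteristic polynomials appear in \cite{GK}. We pass from Fourier transforms to local limits as in \cite{Sto}.

Section~\ref{sec:exact} derives the exact formula. Section~\ref{sec:cp} locates the critical points and proves the phase gaps, and Section~\ref{sec:sd} estimates the integrand. Theorems~\ref{thm:tail} and~\ref{thm:cond} are proved in Sections~\ref{sec:tail} and~\ref{sec:cond}.

\section{An exact formula}\label{sec:exact}

\subsection{Notation}

Write $X=N^{-1/2}\sum_\alpha\xi_\alpha E_\alpha$, where the $\xi_\alpha$ are the independent real variables from which $X$ is built. The $E_\alpha$ form an orthogonal basis of the self-adjoint matrices over $\F$, and $\tr E_\alpha^2=2/\beta$. The diagonal $E_\alpha$ have rank one, and the off-diagonal ones have rank two. The functions $\Lambda_\alpha(t):=\log\E e^{t\xi_\alpha}$ are analytic on a fixed disc $|t|\le\delta_0$, where
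\begin{equation}\label{eq:Lambda}
\Lambda_\alpha(t)=\frac{t^2}2+\frac{\kappa t^4}{24}+O(t^5)\ \ \text{(off-diagonal)},\qquad
\Lambda_\alpha(t)=\frac{\sigma^2t^2}2+O(t^3)\ \ \text{(diagonal)}.
\end{equation}

Let $u$ be uniform on the unit sphere of $\C^N$, \emph{also when $\beta=1$}. We write $\E_u$ for its expectation. For $w\in\C^N$, set $\Pi(w):=ww^*$ if $\beta=2$, and $\Pi(w):=\re(ww^*)$ if $\beta=1$. Put $\Pi:=\Pi(u)$ and $a_\alpha:=\sqrt Nu^*E_\alpha u\in\R$. Then
\begin{equation}\label{eq:a}
Nu^*Xu=\sum_\alpha a_\alpha\xi_\alpha,\quad
\frac1{\sqrt N}\sum_\alpha a_\alpha E_\alpha=\frac2\beta\Pi,\quad
\sum_\alpha a_\alpha^2=\frac{2N}\beta\tr\Pi^2\le2N,\quad
\sum_{\alpha\text{ diag}}|a_\alpha|\le\sqrt{2N}.
\end{equation}
Let $\gamma$ be an independent real standard Gaussian. For a polynomial $p$, set $\widetilde p(\zeta):=\E_\gamma\,p(\zeta+\gamma/\sqrt N)$. With $\chi(z):=\det(z-X)$, define
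\[
W=W(\theta,\zeta,u):=\zeta^{-N}\,\E\bigl[e^{N\theta u^*Xu}\,\widetilde\chi(\zeta)\bigr].
\]

\subsection{The sum over eigenvalues}

\begin{prop}\label{prop:exact}
Let $c_N:=\sqrt{2\pi N}\,N^{N-1}/(N-1)!$, so that $c_N\sim e^N$. For all $t,r\in\C$ and $\theta_0\in\R$,
\[
\E\sum_{j=1}^Ne^{Nt\lambda_j-N\lambda_j^2/2}
=\frac{c_N}{2\pi\ii}\int_{\theta_0+\ii\R}\theta^{N-1}
\Bigl[e^{N\zeta^2/2}\,\E_u(\partial_\zeta-Nr)\bigl(\zeta^NW\bigr)\Bigr]_{\zeta=t-\theta}\dd\theta .
\]
\end{prop}

\begin{proof}
Set $\phi(z):=e^{Ntz-Nz^2/2}$ and $p:=\chi'-Nr\chi$. The term containing $r$ contributes no residue, so
\[
\sum_j\phi(\lambda_j)=\frac1{2\pi\ii}\oint\frac{\phi(z)p(z)}{\chi(z)}\dd z
\]
for a contour around the spectrum. With $\zeta=t-\theta$, completing the square gives
\[
\int_\R e^{-N\theta y}\phi(y)p(y)\dd y=\sqrt{2\pi/N}\,e^{N\zeta^2/2}\,\widetilde p(\zeta).
\]
By Fourier inversion and analytic continuation, for every $z\in\C$,
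\[
\phi(z)p(z)=\frac{\sqrt{2\pi N}}{2\pi\ii}\int_{\theta_0+\ii\R}e^{N\theta z}e^{N\zeta^2/2}\,\widetilde p(\zeta)\dd\theta .
\]
In an eigenbasis of $X$, the vector $(|u_j|^2)_j$ is uniform on the simplex. Hence the Hermite-Genocchi formula for divided differences reads
\[
\frac1{2\pi\ii}\oint\frac{e^{N\theta z}}{\chi(z)}\dd z=\frac{(N\theta)^{N-1}}{(N-1)!}\,\E_ue^{N\theta u^*Xu}.
\]
Combine these identities, use $\widetilde p=(\partial_\zeta-Nr)\widetilde\chi$, and take expectations. Fubini's theorem applies because $e^{N\zeta^2/2}$ has Gaussian decay on the contour and $\|X\|$ has all exponential moments.
\end{proof}

\subsection{Averaging over the entries}

Let $\varsigma_\alpha$ be independent uniform signs for off-diagonal $\alpha$, and $\varsigma_\alpha:=0$ for diagonal $\alpha$. Fix $\delta\in(0,\delta_0]$. Set $t_\alpha:=\theta a_\alpha$ and $\mathcal S:=\{\alpha:|t_\alpha|\le\delta\}$. With any choice of square roots, define
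\[
B:=\frac1{\sqrt N}\sum_\alpha\eta_\alpha E_\alpha,\qquad
\eta_\alpha:=
\begin{cases}
\Lambda_\alpha'(t_\alpha)+\varsigma_\alpha\sqrt{\Lambda_\alpha''(t_\alpha)-1}&\text{if }\alpha\in\mathcal S,\\
\xi_\alpha+\ii\varsigma_\alpha&\text{if }\alpha\notin\mathcal S.
\end{cases}
\]

\begin{lem}\label{lem:reduce}
We have
\[
W=\exp\Bigl(\sum_{\alpha\in\mathcal S}\Lambda_\alpha(t_\alpha)\Bigr)\,
\E\Bigl[\exp\Bigl(\sum_{\alpha\notin\mathcal S}t_\alpha\xi_\alpha\Bigr)\det(1-B/\zeta)\Bigr].
\]
\end{lem}

\begin{proof}
Let $Y:=N^{-1/2}\sum_\alpha\varsigma_\alpha E_\alpha$, and let $M$ be a deterministic matrix. Expand $\E\det(M-\ii Y)$ over permutations. A factor $Y_{jk}$ survives only together with $Y_{kj}$, and such a transposition contributes $1/N$. Thus
\[
\E\det(M-\ii Y)=\sum_{\mathfrak m}N^{-|\mathfrak m|}\det M_{\mathfrak m^c}=\E_\gamma\det(M+\gamma/\sqrt N).
\]
Here $\mathfrak m$ runs over partial matchings of $\{1,\dots,N\}$, and $M_{\mathfrak m^c}$ is the principal submatrix on the unmatched indices. The second equality holds because $\E\gamma^n$ counts the perfect matchings of $n$ points. Therefore $\widetilde\chi(\zeta)=\E_\varsigma\det(\zeta-X-\ii Y)$.

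This determinant has degree at most $\operatorname{rank}E_\alpha$ in the variable $\xi_\alpha+\ii\varsigma_\alpha$. For $\alpha\in\mathcal S$ and any polynomial $f$ of degree at most $\operatorname{rank}E_\alpha$, comparing moments gives
\[
\E\bigl[e^{t_\alpha\xi_\alpha}f(\xi_\alpha+\ii\varsigma_\alpha)\bigr]=e^{\Lambda_\alpha(t_\alpha)}\,\E f(\eta_\alpha).
\]
Apply this to the indices in $\mathcal S$ one at a time.
\end{proof}

\section{Critical points}\label{sec:cp}

From now on, $x$ may depend on $N$, provided that it converges to a point of $(2,\infty)$. By compactness, this gives the uniformity in Theorem~\ref{thm:tail}. Constants $c,C>0$ do not depend on $N$ or $u$, and $N$ is sufficiently large.

\subsection{Phase functions}

The points $z_\pm$ are the critical points of
\begin{equation}\label{eq:Theta}
\Theta(z):=\frac{z^2}2-xz+\log z,
\end{equation}
and $\Delta=\Theta(z_-)-\Theta(z_+)$. Set $q:=\Theta''(z_+)=1-z_-^2>0$, and define
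\[
(\theta_0,m):=\bigl(z_+,\ \log z_++z_+^2/2\bigr)\ \ \text{if }\beta=2,\qquad
(\theta_0,m):=\bigl(x/2,\ x^2/4-1/2\bigr)\ \ \text{if }\beta=1 .
\]
In both cases $\theta_0>1$, and direct computation gives
\begin{equation}\label{eq:ident}
\theta_0+z_+=x+\rho,\qquad 1+\frac{x^2}2+\Theta(z_+)+m-x\theta_0=-\frac{\beta\Delta}2 .
\end{equation}
We use the contours $\theta=\theta_0+\ii\tau$ and $\zeta=z_++\ii s$, with $\tau,s\in\R$. Since $\log(1+y)\le y$,
\begin{equation}\label{eq:zetadecay}
|e^{N\Theta(\zeta)}|\le e^{N\Theta(z_+)}e^{-Nqs^2/2}.
\end{equation}

\subsection{The law of $\Pi$}

If $\beta=2$, set $b(w):=\|w\|^2$. If $\beta=1$, let $S(w)$ be the $2\times2$ Gram matrix of $\re w$ and $\im w$, and set $b(w):=2\sqrt{\det S(w)}$. In the latter case, $S(w)$ and $\Pi(w)$ have the same nonzero eigenvalues, so
\begin{equation}\label{eq:trPi}
\tr\Pi(w)^2=\|w\|^4-b(w)^2/2\ge b(w)^2/2\qquad(\beta=1).
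\end{equation}
For a set of indices $J$, let $u_J$ be $u$ with the coordinates outside $J$ replaced by zero.

\begin{lem}\label{lem:beta}
Let $J$ be deterministic, with $n:=|J|+\beta-2\ge2$. Then $b(u_J)$ has the $\mathrm{Beta}(n,N-n)$ law, interpreted as the point mass at $1$ if $n=N$. In particular, $\E_u\,b(u_J)^{1-n}=\binom{N-1}{n-1}$. For $\beta=1$, the variable $b(u)$ has density $(N-1)b^{N-2}$ on $[0,1]$.
\end{lem}

\begin{proof}
Write $u=G/\|G\|$, where the real and imaginary parts of $G$ have independent standard Gaussian coordinates. Then $b(G_J)=\|G\|^2b(u_J)$, the two factors are independent, and $\|G\|^2$ is chi-square with $2N$ degrees of freedom. The variable $b(G_J)$ is chi-square with $2n$ degrees of freedom. This is clear for $\beta=2$. For $\beta=1$, Gram-Schmidt shows that $\det S(G_J)$ is a product of independent chi-squares with $n+1$ and $n$ degrees of freedom, and the duplication formula for $\Gamma$ gives the claim. Now compare moments.
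\end{proof}

\subsection{Phase gaps}

The first gap concerns localized $u$. Set $D:=\{j:|u_j|\le N^{-1/3}\}$, $\ell(u):=1-\|u_D\|^2$, and
\[
F(\tau,u):=|\theta|\exp\Bigl(\frac{\theta_0^2\tr\Pi^2-\tau^2\tr\Pi(u_D)^2}\beta\Bigr).
\]

\begin{lem}\label{lem:gapu}
For all $K,\ell_0>0$, there is $c>0$ such that $\E_u\bigl[F(\tau,u)^N\mathbf 1_{\ell(u)>\ell_0}\bigr]\le e^{N(m-c)}$ for $|\tau|\le K$.
\end{lem}

\begin{proof}
Write $b_D:=b(u_D)$. We first show that $\log(b_DF)\le m-c$ whenever $\ell(u)\ge\ell_0$. For $\beta=2$, we have $b_D\le1-\ell_0$ and
\[
\log(b_DF)-m=\tfrac12\log\bigl(b_D^2+\tau^2b_D^2/\theta_0^2\bigr)-\tfrac12\tau^2b_D^2\le\tfrac12(b_D^2-1).
\]
For $\beta=1$, we have $S(u_D)\le S(u)$, and so $b_D\le b(u)$. By \eqref{eq:trPi}, with $y:=|\theta|b_D$,
\[
\log(b_DF)\le\theta_0^2+\log y-y^2/2\le\theta_0^2-1/2=m .
\]
Equality throughout requires $b(u)=b_D>0$. This forces $S(u_D)=S(u)$, that is, $\ell(u)=0$. The function $b_DF$ is continuous in $(\tau,S(u),S(u_D))$, which ranges in a compact set independent of $N$. The claim follows.

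Since $|D^c|\le N^{2/3}$, the set $D$ takes $e^{o(N)}$ values $J$. For each of them, Lemma~\ref{lem:beta} bounds the contribution of $\{D=J\}$ by
\[
\binom{N-1}{n-1}\sup_{\ell(u)\ge\ell_0}\bigl(b_D^{(n-1)/N}F\bigr)^N .
\]
The binomial coefficient is $e^{o(N)}$. Also $F$ is bounded, and $b^{(n-1)/N}\to b$ uniformly on $[0,1]$. This proves the lemma.
\end{proof}

The second gap concerns a second outlier or a localized eigenvector. Estimates of this kind are in \cite{GH20,GH22,CDG}. We include a short proof under our hypotheses. Let $\msc$ be the semicircle law on $[-2,2]$.

\begin{lem}\label{lem:gapX}
\begin{enumerate}
\item[\textnormal{(a)}] Let $f$ be smooth with $f''$ compactly supported, and let $\epsilon>0$. Then
\[
\prob\Bigl(\Bigl|N^{-1}\tr f(X)-\int f\dd\msc\Bigr|>\epsilon\Bigr)\le e^{-cN^2}.
\]
\item[\textnormal{(b)}] Fix $k\in\{1,2\}$, $x_1,\dots,x_k>2$ and $\epsilon\ge0$. Write $z_j:=z_+(x_j)$ and $q_j:=1-z_j^{-2}$. Then
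\[
\limsup_{N\to\infty}\frac1N\log\prob\bigl(\lambda_j\ge x_j\text{ for }j\le k,\ \|v\|_\infty\ge\epsilon\bigr)
\le-\frac\beta2\Bigl(\sum_{j\le k}\Delta(x_j)+q_1\epsilon^2\Bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Truncate the $\xi_\alpha$ at a large constant and recenter them, obtaining $X^\circ$. Since $\xi_\alpha^2$ has an exponential moment, Cram\'er's bound makes $N^{-1}\tr(X-X^\circ)^2$ as small as we wish, outside an event of probability $e^{-cN^2}$. By the Hoffman-Wielandt inequality, it suffices to treat $X^\circ$. For bounded entries and convex Lipschitz $f$, a fixed deviation of $N^{-1}\tr f(X^\circ)$ from its mean has probability at most $4e^{-cN^2}$ \cite[Theorem~1.1]{GZ}. Our $f$ is a difference of two such functions. Wigner's theorem identifies the limit of the mean.

(b) Let $v_1=v,v_2$ be orthonormal eigenvectors for $\lambda_1,\lambda_2$. By a union bound and symmetry, we may replace $\|v\|_\infty\ge\epsilon$ by $|v(1)|\ge\epsilon$. We choose the phase so that $v(1)\ge0$.

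Let $w_1,\dots,w_k$ be independent Gaussian vectors in $\F^N$ with covariance $I/N$. The mean of $w_1$ is $\epsilon\sqrt{q_1}\,e_1$, and that of $w_2$ is zero. Set $M:=\sum_jz_jw_jw_j^*$ and
\[
L(X):=\E_w\exp\Bigl(\frac{\beta N}2\bigl(\tr MX-\tfrac12\tr M^2\bigr)\Bigr).
\]
The bound on the Laplace transforms in Definition~\ref{def:W} gives $\E L(X)\le1$.

Choose a smooth positive function $f_j$ that equals $1/(z_j(x_j-y))$ for $y\in[-2,2]$ and is constant outside a compact set. The standard semicircle integrals are
\[
\int f_j\dd\msc=z_j^{-2},\qquad\int yf_j\dd\msc=z_j^{-3},\qquad
\int\log f_j\dd\msc=-2\log z_j-\tfrac12z_j^{-2}.
\]
By (a), we may assume that the corresponding empirical averages are within $\epsilon'$ of these values, for any fixed $\epsilon'>0$.

Let $Q$ be the law under which the $w_j$ are independent Gaussians with means $\sqrt{q_j}\,v_j$ and covariances $f_j(X)/N$. On the event in (b), up to errors $O(\epsilon')+o(1)$,
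\[
\E_Q\tr MX\ge\sum_j(z_jq_jx_j+z_j^{-2})=\sum_jz_j^2,\qquad \E_Q\tr M^2=\sum_jz_j^2 .
\]
The cross term in $\tr M^2$ is negligible because $v_1\perp v_2$. With the same errors, the relative entropy of $Q$ with respect to the original law of the $w_j$, divided by $\beta N/2$, is at most
\[
\sum_j\Bigl(q_j+z_j^{-2}-1+2\log z_j+\tfrac12z_j^{-2}\Bigr)-q_1\epsilon^2 .
\]
Jensen's inequality now gives $\frac2{\beta N}\log L(X)\ge\sum_j\Delta(x_j)+q_1\epsilon^2-O(\epsilon')-o(1)$. Apply Markov's inequality and let $\epsilon'\downarrow0$.
\end{proof}

\section{Steepest-descent estimates}\label{sec:sd}

\subsection{Uniform bounds}

\begin{lem}\label{lem:bound}
For all unit vectors $u$, all $\tau\in\R$ and all $|\zeta|\ge1$,
\begin{equation}\label{eq:bound1}
|W|\le\exp\Bigl(C|\theta|^2+\frac N\beta\theta_0^2\tr\Pi^2\Bigr).
\end{equation}
For all $K,\epsilon>0$, there is $C'$ such that, if also $|\tau|\le K$, then
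\begin{equation}\label{eq:bound2}
|\theta|^N|W|\le C'e^{\epsilon N\tau^2}F(\tau,u)^N .
\end{equation}
For $\zeta\in z_++\ii\R$, both bounds hold for $\partial_\zeta W$ as well, with larger constants.
\end{lem}

\begin{proof}
We use Lemma~\ref{lem:reduce}. Applying $\log y\le y-1$ to the eigenvalues of $(1-B/\zeta)^*(1-B/\zeta)$ gives
\begin{equation}\label{eq:det}
|\det(1-B/\zeta)|\le\exp\Bigl(-\re\frac{\tr B}\zeta+\frac1N\sum_\alpha|\eta_\alpha|^2\Bigr).
\end{equation}
For $\alpha\in\mathcal S$, \eqref{eq:Lambda} gives $|\eta_\alpha|\le C|t_\alpha|$. By \eqref{eq:a}, these indices contribute at most $C|\theta|^2$ to the exponent in \eqref{eq:det}.

An index $\alpha\notin\mathcal S$ contributes at most $c_\alpha\xi_\alpha+(\xi_\alpha^2+1)/N$. Here $c_\alpha$ is deterministic, $|c_\alpha|\le2/\sqrt N$, and $c_\alpha=0$ off the diagonal. Write $e^{\xi^2/N}=\E_\gamma e^{\sqrt{2/N}\gamma\xi}$ and use the bound on the Laplace transform. For real $a$, this gives
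\[
\log\E\exp\Bigl((a+c_\alpha)\xi_\alpha+\frac{\xi_\alpha^2+1}N\Bigr)\le\frac{a^2}2+|ac_\alpha|+\frac{C(1+a^2)}N .
\]
We take $a=\theta_0a_\alpha$. There are at most $2N|\theta|^2/\delta^2$ such indices, so by \eqref{eq:a} the last two terms sum to at most $C|\theta|^2$. Hence
\begin{equation}\label{eq:bound0}
\log|W|\le C|\theta|^2+\sum_{\alpha\in\mathcal S}\re\Lambda_\alpha(t_\alpha)+\frac{\theta_0^2}2\sum_{\alpha\notin\mathcal S}a_\alpha^2 .
\end{equation}
Since $\re\Lambda_\alpha(t_\alpha)\le\Lambda_\alpha(\theta_0a_\alpha)\le\theta_0^2a_\alpha^2/2$, we obtain \eqref{eq:bound1}.

Now let $|\tau|\le K$, and let $\alpha$ be off-diagonal with both matrix indices in $D$. Then $|a_\alpha|\le2N^{-1/6}$, so $\alpha\in\mathcal S$. Moreover, $\Lambda_\alpha''=1+o(1)$ on the segment from $\theta_0a_\alpha$ to $t_\alpha$. Taylor's formula in the imaginary direction gives
\[
\re\Lambda_\alpha(t_\alpha)\le\tfrac12\theta_0^2a_\alpha^2-\tfrac12(1-o(1))\tau^2a_\alpha^2 .
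\]
The sum of $a_\alpha^2$ over these $\alpha$ is at least $\frac{2N}\beta\tr\Pi(u_D)^2-2N^{1/3}$, because $N\sum_{j\in D}|u_j|^4\le N^{1/3}$. Inserting this in \eqref{eq:bound0} proves \eqref{eq:bound2}. The last statement follows from Cauchy's estimate on discs of radius $z_+-1$.
\end{proof}

\subsection{Local asymptotics}

Let the list $(p_k)$ be $(z_+)$ if $\beta=2$, and $(z_+,z_-)$ if $\beta=1$. Set
\[
(Q_4,Q_2):=
\begin{cases}
\bigl(6z_+^4,\ 2z_+^2\bigr)&\text{if }\beta=2,\\
\bigl(\frac12(9z_+^4+6+9z_-^4),\ \frac12(3z_+^2+2+3z_-^2)\bigr)&\text{if }\beta=1,
\end{cases}
\]
and define
\[
\mathsf A(\zeta):=\prod_k\Bigl(1-\frac{p_k}\zeta\Bigr)
\exp\Bigl(\frac{\kappa Q_4}{24}+\frac{(\sigma^2-1)Q_2}2-\frac{\sigma^2-1}\zeta\sum_kp_k-\frac\kappa{4\zeta^2}\sum_kp_k^2\Bigr).
\]
At $\zeta=z_+$, the exponent equals $\Psi_\beta$ of \eqref{eq:Psi}. Therefore
\begin{equation}\label{eq:A}
\mathsf A(z_+)=0,\qquad\mathsf A'(z_+)=z_+^{-1}q^{2-\beta}e^{\Psi_\beta}.
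\end{equation}

\begin{lem}\label{lem:local}
Let $\tau\to0$. If $\beta=1$, condition on $b(u)=b_N$, where $b_N=1/\theta_0+o(1)$. Then $\ell(u)=0$ with probability tending to one, and
\[
e^{-N\theta^2\tr\Pi^2/\beta}\,W(\theta,\zeta,u)-\mathsf A(\zeta)\to0
\]
in probability, locally uniformly in $|\zeta|>1$.
\end{lem}

\begin{proof}
For $\beta=1$, invariance under the orthogonal group gives
\[
2\theta\Pi=p_1'ww^T+p_2'w'w'^T,\qquad p_{1,2}'=\theta\Bigl(1\pm\sqrt{1-b_N^2}\Bigr)=z_\pm+o(1),
\]
where $(w,w')$ is a uniform orthonormal pair in $\R^N$. So for both values of $\beta$, the nonzero eigenvalues of $\frac2\beta\theta\Pi$ are $p_k+o(1)$. With probability tending to one, $\max_j|u_j|\le N^{-1/2}\log N$. On this event $\ell(u)=0$ and $|t_\alpha|\le CN^{-1/2}\log^2N$, so every $\alpha$ lies in $\mathcal S$.

We claim that $\sum_{\text{off}}t_\alpha^4=Q_4+o(1)$ and $\sum_{\text{diag}}t_\alpha^2=Q_2+o(1)$ in probability. For $\beta=1$, these sums are, up to $o(1)$,
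\[
\frac12\sum_{n=0}^4\binom4nz_+^nz_-^{4-n}\Bigl(N\sum_jw_j^nw_j'^{\,4-n}\Bigr)^2
\qquad\text{and}\qquad
\frac N2\sum_j\bigl(z_+w_j^2+z_-w_j'^{\,2}\bigr)^2 .
\]
For $\beta=2$, they are, up to $o(1)$,
\[
\frac{z_+^4}2\Bigl(3\Bigl(N\sum_j|u_j|^4\Bigr)^2+\Bigl|N\sum_ju_j^4\Bigr|^2\Bigr)
\qquad\text{and}\qquad
z_+^2N\sum_j|u_j|^4 .
\]
The claim follows from the law of large numbers for Gaussian vectors. By \eqref{eq:Lambda} and \eqref{eq:a},
\begin{equation}\label{eq:sumL}
\sum_\alpha\Lambda_\alpha(t_\alpha)=\frac N\beta\theta^2\tr\Pi^2+\frac{\kappa Q_4}{24}+\frac{(\sigma^2-1)Q_2}2+o(1).
\end{equation}

Write $B=\frac2\beta\theta\Pi+R$, so that $R=N^{-1/2}\sum_\alpha(\eta_\alpha-t_\alpha)E_\alpha$. The part of $R$ that does not involve the signs has Hilbert-Schmidt norm $o(1)$. The remaining part $R_1$ has bounded Hilbert-Schmidt norm, and its entries are centered and $O(N^{-1}\log^2N)$. Hence $\E_\varsigma\tr(R_1R_1^*)^2=O(N^{-1}\log^8N)$, and $\|R\|\to0$ in probability. By \eqref{eq:Lambda} and \eqref{eq:a},
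\[
\tr R=(\sigma^2-1)\sum_kp_k+o(1),\qquad
\tr R^2=\frac2{\beta N}\sum_{\text{off}}\frac{\kappa t_\alpha^2}2+o(1)=\frac\kappa2\sum_kp_k^2+o(1).
\]
The higher traces of $R$ are negligible, and $\Pi$ has rank at most two. Thus
\begin{align*}
\det(1-B/\zeta)&=\det(1-R/\zeta)\,\det\Bigl(1-(\zeta-R)^{-1}\tfrac2\beta\theta\Pi\Bigr)\\
&=\exp\Bigl(-\frac{\tr R}\zeta-\frac{\tr R^2}{2\zeta^2}\Bigr)\prod_k\Bigl(1-\frac{p_k}\zeta\Bigr)+o(1).
\end{align*}
By \eqref{eq:det}, this determinant is bounded, so we may average over the signs. The result follows from \eqref{eq:sumL} and Lemma~\ref{lem:reduce}.
\end{proof}

\section{The conditioning event}\label{sec:tail}

Set $y_j:=N(\lambda_j-x)$, and define the positive measure
\[
\nu_N:=\frac1{\rho\,\PN}\,\E\sum_je^{\rho y_j-y_j^2/(2N)}\,\delta_{y_j}.
\]
We show that $\nu_N$ converges to Lebesgue measure. The test functions are $\psi(y)=\int\widehat\psi(\omega)e^{\ii\omega y}\dd\omega$, with $\widehat\psi$ smooth and supported in $[-K_0,K_0]$ for some $K_0$.

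\begin{prop}\label{prop:nu}
We have $\int\psi\dd\nu_N\to\int\psi\dd y$. Moreover, $|\int\psi\dd\nu_N|\le C\|\widehat\psi\|_{C^1}$ for $N\ge N_0$, where $C$ and $N_0$ depend on $\psi$ only through $K_0$.
\end{prop}

\subsection{The double integral}

For $t=x+\rho+\ii\omega$, we have
\[
e^{(\rho+\ii\omega)y_j-y_j^2/(2N)}=e^{Nt\lambda_j-N\lambda_j^2/2}\,e^{-Ntx+Nx^2/2}.
\]
Apply Proposition~\ref{prop:exact} with $r=1/z_+$, and integrate against $\widehat\psi(\omega)$. By \eqref{eq:ident}, the variable $\zeta=t-\theta$ equals $z_++\ii s$ with $s=\omega-\tau$. Our choice of $r$ gives
\[
e^{N\zeta^2/2-Nx\zeta}\,(\partial_\zeta-Nr)(\zeta^NW)=e^{N\Theta(\zeta)}\Bigl(\partial_\zeta W-\frac{N\Theta'(\zeta)}{z_+\zeta-1}\,W\Bigr).
\]
Integrating the last term by parts in $s$ removes the large factor $N$. We obtain
\begin{equation}\label{eq:double}
\rho\,\PN\int\psi\dd\nu_N=\frac{c_Ne^{Nx^2/2}}{2\pi}\iint_{\R^2}\theta^{N-1}e^{-Nx\theta}e^{N\Theta(\zeta)}\,\E_u[V]\dd\tau\dd s,
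\end{equation}
where
\[
V:=\widehat\psi(\tau+s)\,\partial_\zeta W-\ii\,\partial_s\Bigl(\frac{\widehat\psi(\tau+s)\,W}{z_+\zeta-1}\Bigr).
\]
Since $|z_+\zeta-1|\ge z_+^2-1$, the bounds of Lemma~\ref{lem:bound} hold for $V$, with an additional factor $C\|\widehat\psi\|_{C^1}$.

Fix $\ell_0\in(0,1)$ such that $(1-\ell_0)^2-\theta_0^{-2}$ is bounded below by a positive constant. For a large constant $K$, we split the double integral in \eqref{eq:double} into three parts. We compare them with
\[
\mathcal M_N:=N^{-\beta/2}e^{N(m-x\theta_0+\Theta(z_+))}.
\]
By \eqref{eq:ident}, $c_Ne^{Nx^2/2}\mathcal M_N$ is of the same order as $\PN$.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Region}&\textbf{Estimate used}&\textbf{Size}\\
\hline
$|\tau|\le K$, $\ell(u)\le\ell_0$&\eqref{eq:bound2} and Lemma~\ref{lem:local}&$\mathcal M_N$\\
$|\tau|\le K$, $\ell(u)>\ell_0$&\eqref{eq:bound2} and Lemma~\ref{lem:gapu}&$O(e^{-cN}\mathcal M_N)$\\
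$|\tau|>K$&\eqref{eq:bound1} and \eqref{eq:zetadecay}&$O(e^{-cN}\mathcal M_N)$\\
\hline
\end{tabular}
\end{center}

\subsection{The leading contribution}

Let $|\tau|\le K$ and $\ell(u)\le\ell_0$. Since $\Pi(u_D)$ has rank at most $2/\beta$, we have $\beta^{-1}\tr\Pi(u_D)^2\ge(1-\ell_0)^2/2$. Also $|\theta|\le\theta_0e^{\tau^2/(2\theta_0^2)}$. Thus \eqref{eq:bound2}, with $\epsilon$ small, gives
\[
|\theta|^N|V|\le C\|\widehat\psi\|_{C^1}\,e^{-cN\tau^2}F(0,u)^N .
\]
For $\beta=2$, we have $F(0,u)=e^m$. For $\beta=1$, write $b=b(u)$. Then \eqref{eq:trPi} and the inequality $\log y\le y-1$ give
\[
(N-1)b^{N-2}F(0,u)^N\le CNe^{Nm}e^{-(N-2)(\theta_0b-1)^2/2}.
\]
Together with \eqref{eq:zetadecay} and Lemma~\ref{lem:beta}, these estimates dominate the integrand by a Gaussian function of the local variables
\[
\tau'=\sqrt N\tau,\qquad s'=\sqrt Ns,\qquad\text{and, if $\beta=1$,}\quad b'=\sqrt N(b-1/\theta_0).
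\]
In particular, this region contributes $O(\|\widehat\psi\|_{C^1}\mathcal M_N)$.

Fix the local variables. By \eqref{eq:bound1}, the quantity $e^{-N\theta^2\tr\Pi^2/\beta}V$ is bounded uniformly in $u$. By Lemma~\ref{lem:local} and \eqref{eq:A}, up to $o(1)$ in probability it equals
\begin{equation}\label{eq:amp}
\widehat\psi(0)\,\mathsf A'(z_+)\Bigl(1+\frac1{z_+^2-1}\Bigr)=\widehat\psi(0)\,z_+^{-1}q^{1-\beta}e^{\Psi_\beta}.
\end{equation}

It remains to evaluate the Gaussian integrals. The $s$-integral gives $\sqrt{2\pi/(Nq)}\,e^{N\Theta(z_+)}$. For $\beta=2$, the remaining factor is $\theta^{-1}e^{N\Theta(\theta)}$, and the $\tau$-integral gives $z_+^{-1}\sqrt{2\pi/(Nq)}\,e^{N(m-x\theta_0)}$. For $\beta=1$, the remaining factor is
\[
\frac{N-1}{\theta b^2}\exp\Bigl(N\bigl(\theta^2-x\theta+\log(\theta b)-\tfrac12\theta^2b^2\bigr)\Bigr)
=N\theta_0\,e^{N(m-x\theta_0)}e^{-\tau'^2-(\theta_0b'+\ii\tau'/\theta_0)^2}(1+o(1)).
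\]
Its $(\tau,b)$-integral gives $\pi e^{N(m-x\theta_0)}$.

We multiply these factors by \eqref{eq:amp} and the prefactor in \eqref{eq:double}. Using \eqref{eq:ident} and $qz_+=\sqrt{x^2-4}$, dominated convergence shows that this region contributes
\[
\bigl(\widehat\psi(0)+o(1)\bigr)\,e^{\Psi_\beta-\beta N\Delta/2}\times
\begin{cases}
\sqrt{\pi/(2Nz_+)}\,(x^2-4)^{-1/4}&\text{if }\beta=1,\\
N^{-1}(x^2-4)^{-1}&\text{if }\beta=2,
\end{cases}
\]
to the right side of \eqref{eq:double}. In both cases, this equals $\rho\,\PN\bigl(2\pi\widehat\psi(0)+o(1)\bigr)$.

\subsection{Remainder}

If $|\tau|>K$, then $V$ vanishes unless $|s+\tau|\le K_0$. By \eqref{eq:zetadecay} and \eqref{eq:bound1}, the integrand is at most
\[
\|\widehat\psi\|_{C^1}\,e^{CN}|\theta|^Ne^{C\tau^2-Nq(|\tau|-K_0)^2/2}.
\]
Choose $K$ so large that its integral is at most $\|\widehat\psi\|_{C^1}e^{-N}\mathcal M_N$.

In the region $|\tau|\le K$, $\ell(u)>\ell_0$, let $c$ be the gap in Lemma~\ref{lem:gapu}. Apply \eqref{eq:bound2} with $\epsilon=c/(4K^2)$. This region then contributes $O(\|\widehat\psi\|_{C^1}e^{-cN/2}\mathcal M_N)$. Since $\int\psi\dd y=2\pi\widehat\psi(0)$, Proposition~\ref{prop:nu} is proved.

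\subsection{Proof of Theorem~\ref{thm:tail}}

There is a test function $\psi_0\ge0$ with $\psi_0\ge1$ on $[-1,1]$: square a suitable real test function. Applying the bound in Proposition~\ref{prop:nu} to its translates gives
\begin{equation}\label{eq:growth}
\nu_N([j-1,j+1])\le C(1+|j|),\qquad j\in\mathbb Z .
\end{equation}
Hence every subsequence of $(\nu_N)$ has a further subsequence that converges vaguely, and also against all Schwartz functions. The limit agrees with Lebesgue measure on our test functions, which are dense in Schwartz space. So $\nu_N$ converges vaguely to Lebesgue measure.

On $[0,\rho N]$, we have $e^{-\rho y+y^2/(2N)}\le e^{-\rho y/2}$. Therefore, by \eqref{eq:growth},
\[
\E\,\#\{j:x<\lambda_j\le x+\rho\}=\rho\,\PN\int_{(0,\rho N]}e^{-\rho y+y^2/(2N)}\dd\nu_N(y)=\PN(1+o(1)).
\]
The left side differs from $\prob(\lambda_1>x)$ by at most $\prob(\lambda_1>x+\rho)+N\prob(\lambda_2>x)$. By Lemma~\ref{lem:gapX}(b), this is $O(e^{-cN}\PN)$. The theorem follows. \qed

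\section{Fluctuations under the conditioning}\label{sec:cond}

We prove Theorem~\ref{thm:cond} by comparing $X$ with a minor. Write
\[
X=\begin{pmatrix}X'&Y\\Y^*&Z\end{pmatrix},
\]
where $X'$ has size $N-k$. Let $\lambda':=\lambda^{(k)}$, let $v'$ be a corresponding unit eigenvector of $X'$, and set $s_N:=N(\lambda'-x)$.

\subsection{The minor}

The matrix $\sqrt{N/(N-k)}\,X'$ is a Wigner matrix of size $N-k$. For this matrix, the event $s_N>s$ corresponds to the level $x+(s+kx/2)/N+O(N^{-2})$. By \eqref{eq:z}, $\frac\beta2\Delta-\frac12\rho x=-\beta\log z_+$. Hence Theorem~\ref{thm:tail} gives, for every $s\in\R$,
\begin{equation}\label{eq:ratio}
\frac{\prob(s_N>s)}{\prob(\lambda_1>x)}\to\exp\Bigl(\frac{\beta k\Delta}2-\rho\Bigl(s+\frac{kx}2\Bigr)\Bigr)=z_+^{-\beta k}e^{-\rho s}.
\end{equation}

Fix $K>0$ and condition on $|s_N|\le K$. By \eqref{eq:ratio}, this event has probability of order $\PN$. So Lemma~\ref{lem:gapX} implies three facts under this conditioning, each holding in probability: the empirical spectral measure of $X'$ converges to $\msc$, its second eigenvalue is at most $(x+2)/2$ for large $N$, and $\|v'\|_\infty\to0$.

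The blocks $Y$ and $Z$ are independent of $X'$. By Lindeberg's theorem, $g_N:=\sqrt NY^*v'$ converges in law to a standard Gaussian vector $g\in\F^k$, asymptotically independent of $s_N$. Define the $k\times k$ matrix
\[
T(\lambda):=\lambda-Z-Y^*(\lambda-X')^{-1}(1-v'v'^*)Y .
\]
The operator $(\lambda-X')^{-1}(1-v'v'^*)$ is bounded and Lipschitz in $\lambda$ near $x$, and its normalized trace tends to $\int(x-y)^{-1}\dd\msc=z_-$. A variance bound for the quadratic forms gives
\[
T(\lambda)=(x-z_-)I+o(1)=z_+I+o(1)
\]
in probability, uniformly for $0\le\lambda-\lambda'\le N^{-1/2}$.

\subsection{Restoring the last columns}

For $\lambda>\lambda'$, the Schur complement of $\lambda-X'$ in $\lambda-X$ is
\[
T(\lambda)-\frac{g_Ng_N^*}{N(\lambda-\lambda')} .
\]
So, in the above range, $\lambda>\lambda_1$ if and only if $N(\lambda-\lambda')>g_N^*T(\lambda)^{-1}g_N$. It follows that $N(\lambda_1-\lambda')=\|g_N\|^2/z_++o(1)$.

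The same argument applies to each intermediate minor. Numbering the coordinates of $g_N$ from the last column backwards, we get
\[
N(\lambda^{(j-1)}-\lambda^{(j)})=|g_{N,j}|^2/z_++o(1),\qquad1\le j\le k .
\]
The kernel of the Schur complement at $\lambda_1$ is spanned by $\eta:=N^{-1/2}T(\lambda_1)^{-1}g_N$. The corresponding eigenvector of $X$ is $\bigl((\lambda_1-X')^{-1}Y\eta,\ \eta\bigr)$. Since $v'^*Y\eta=\lambda_1-\lambda'$, its first block is $v'+O(N^{-1/2})$ in probability. Thus
\[
N|v(N+1-j)|^2=|g_{N,j}|^2/z_+^2+o(1).
\]

Let $\mathcal V_N$ be the random vector on the left side in Theorem~\ref{thm:cond}. Let $H\ge0$ be continuous with compact support in $(0,\infty)\times\R^{2k}$. We keep only the event $|s_N|\le K$, use \eqref{eq:ratio}, and then let $K\to\infty$. This gives
\begin{multline*}
\liminf_{N\to\infty}\E\bigl[H(\mathcal V_N)\mid\lambda_1>x\bigr]\\
\ge z_+^{-\beta k}\int_\R\rho e^{-\rho s}\,\E H\Bigl(s+\frac{\|g\|^2}{z_+},\ \Bigl(\frac{|g_j|^2}{z_+}\Bigr)_j,\ \Bigl(\frac{|g_j|^2}{z_+^2}\Bigr)_j\Bigr)\dd s .
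\end{multline*}
Substitute $y=s+\|g\|^2/z_+$ and $h=g/z_+$. The density of $g$ is proportional to $e^{-\beta\|g\|^2/2}$, and $\rho/z_+=\frac\beta2(1-z_+^{-2})$. So the factor $z_+^{-\beta k}e^{\rho\|g\|^2/z_+}$ makes $h$ a standard Gaussian vector, and the right side equals
\[
\int_0^\infty\rho e^{-\rho y}\,\E H\bigl(y,\ (z_+|h_j|^2)_j,\ (|h_j|^2)_j\bigr)\dd y .
\]
This is the integral of $H$ against the claimed limit law. Since that law has total mass one, the lower bound for all such $H$ implies convergence in distribution. Theorem~\ref{thm:cond} is proved. \qed

\begin{thebibliography}{99}
\small
\bibitem{AGH} F.~Augeri, A.~Guionnet, and J.~Husson. Large deviations for the largest eigenvalue of sub-Gaussian matrices. \emph{Comm. Math. Phys.} 383, 2021.
\bibitem{BR} R.~R. Bahadur and R.~Ranga Rao. On deviations of the sample mean. \emph{Ann. Math. Statist.} 31, 1960.
\bibitem{BBP} J.~Baik, G.~Ben Arous, and S.~P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33, 2005.
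\bibitem{BCT} J.~Baik, D.~Cordaro, and T.~Tripathi. Conditional exponential directed last passage percolation under a one-point upper large deviation event. Preprint, 2025.
\bibitem{BL} J.~Baik and J.~O. Lee. Fluctuations of the free energy of the spherical Sherrington-Kirkpatrick model. \emph{J. Stat. Phys.} 165, 2016.
\bibitem{BT} J.~Baik and T.~Tripathi. One-point fluctuations for exponential last passage percolation under upper-tail conditioning. arXiv:2608.20552, 2026.
\bibitem{BDG} G.~Ben Arous, A.~Dembo, and A.~Guionnet. Aging of spherical spin glasses. \emph{Probab. Theory Related Fields} 120, 2001.
\bibitem{BN} G.~Borot and C.~Nadal. Right tail asymptotic expansion of Tracy-Widom beta laws. \emph{Random Matrices Theory Appl.} 1, 2012.
\bibitem{CDG} N.~A. Cook, R.~Ducatez, and A.~Guionnet. Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823, 2023.
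\bibitem{DS} R.~Dadlani and S.~Sun. Conditional flat exponential directed last passage percolation under a one-point upper large deviation event. arXiv:2610.09018, 2026.
\bibitem{Efe} K.~Efetov. \emph{Supersymmetry in Disorder and Chaos}. Cambridge University Press, 1997.
\bibitem{EKS} P.~Eichelsbacher, T.~Kriecherbauer, and K.~Sch\"uler. Precise deviations results for the maxima of some determinantal point processes: the upper tail. \emph{SIGMA} 12, 2016.
\bibitem{EX} L.~Erd\H{o}s and Y.~Xu. Small deviation estimates for the largest eigenvalue of Wigner matrices. \emph{Bernoulli} 29, 2023.
\bibitem{FS} O.~N. Feldheim and S.~Sodin. A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} 20, 2010.
\bibitem{For} P.~J. Forrester. Spectral density asymptotics for Gaussian and Laguerre $\beta$-ensembles in the exponentially small region. \emph{J. Phys. A} 45, 2012.
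\bibitem{GG} C.~D. Godsil and I.~Gutman. On the matching polynomial of a graph. In \emph{Algebraic Methods in Graph Theory}, North-Holland, 1981.
\bibitem{GK} F.~G\"otze and H.~K\"osters. On the second-order correlation function of the characteristic polynomial of a Hermitian Wigner matrix. \emph{Comm. Math. Phys.} 285, 2009.
\bibitem{GH20} A.~Guionnet and J.~Husson. Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.} 48, 2020.
\bibitem{GH22} A.~Guionnet and J.~Husson. Asymptotics of $k$ dimensional spherical integrals and applications. \emph{ALEA} 19, 2022.
\bibitem{GZ} A.~Guionnet and O.~Zeitouni. Concentration of the spectral measure for large matrices. \emph{Electron. Commun. Probab.} 5, 2000.
\bibitem{Joh} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209, 2000.
\bibitem{LY} J.~O. Lee and J.~Yin. A necessary and sufficient condition for edge universality of Wigner matrices. \emph{Duke Math. J.} 163, 2014.
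\bibitem{Liu} Z.~Liu. Multipoint distribution of TASEP. \emph{Ann. Probab.} 50, 2022.
\bibitem{Sos} A.~Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.} 207, 1999.
\bibitem{Sto} C.~Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36, 1965.
\end{thebibliography}

\end{document}
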